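\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Van}{\mathrm{Van}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{Deformations and $\ell$-independence over local fields}
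\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove $\ell$-independence, up to Frobenius semisimplification and including the case $\ell=p$, for each cohomology group of a smooth projective variety over a local field, provided that the variety can be deformed to one with good reduction. The weight--monodromy conjecture is proved under the same hypothesis. In equal characteristic the hypothesis is automatic, so this extends the theorem of Chiarellotto and Lazda to mixed characteristic. There is no condition on $p$, or on the reduction of the variety itself. The same conclusions hold for varieties which degenerate into sufficiently simple pieces, for example Calabi--Yau threefolds with a degeneration at infinite distance.
\end{abstract}

\maketitle

\section{Introduction}

A smooth projective variety $X$ over a local field $F$ of residue characteristic $p$ gives rise, for every prime $\ell$, to Weil--Deligne representations $H^i_\ell(X)$. Two things are expected of them. They should not depend on $\ell$, a conjecture which goes back to Serre and Tate and was extended to $\ell=p$ by Fontaine \cite{Fon94}. They should also satisfy Deligne's weight--monodromy conjecture. If $X$ has good reduction then both statements follow, up to Frobenius semisimplification, from the Weil conjectures.

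When $F$ has characteristic $p$ both are known whatever the reduction. Weight--monodromy is due to Deligne \cite{Del80}, Terasoma and Ito \cite{Ito05a}, and to Lazda and P\'al \cite{LP16} for $\ell=p$. Independence of $\ell$ is due to Chiarellotto and Lazda \cite[Theorem 6.1]{CL18}, and to Lu and Zheng \cite{LZ19} for $\ell\neq p$. These proofs replace $X$ by a variety over a global function field, and then use $L$-functions.

No such argument is available when $F$ is a $p$-adic field. Here the alternating sum over $i$ of the traces is independent of $\ell$ \cite{Och99}, but the individual groups are understood only in special cases. Surfaces were treated by Rapoport and Zink \cite{RZ82} and T.~Saito \cite{TSa03}, and Kisin and Zhou \cite{KZ} have finer results for abelian varieties. Weight--monodromy is known for $p$-adically uniformised varieties \cite{Ito05b}, and for complete intersections in toric varieties by the theorem of Scholze \cite{Sch12} and its $p$-adic analogue \cite{BKV}. More recent work concerns hyper-K\"ahler varieties \cite{IZ}, and semistable varieties whose log special fibre lifts to characteristic $0$ \cite{Nak}.

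Every smooth projective variety over $k(\!(t)\!)$ lies in a smooth projective family which also has a fibre with good reduction. Our aim is to show that this property alone is enough, in any characteristic. More precisely, we will prove both conjectures in the following cases.
\begin{enumerate}
\item Varieties which are deformation equivalent to a variety with good reduction (Theorem \ref{main1}).
\item Varieties admitting a semistable degeneration whose strata are built, motivically, from surfaces and from varieties with good reduction (Theorem \ref{main2}).
\end{enumerate}
The families here are over $\bar F$, and nothing is assumed about their integral models. The first case contains, for instance, all smooth complete intersections of sufficiently ample divisors in a polarised variety with good reduction, and all deformations of these. For complete intersections in projective space it gives a proof of Scholze's theorem without perfectoid spaces.

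The starting point is M.~Saito's observation \cite{MSa00} that the Hodge-theoretic proof of weight--monodromy \cite{MSa88,GN90} would work over $F$ if one knew the standard conjectures over the residue field. We force these conjectures to hold by passing to Andr\'e's motives \cite{And96} modulo numerical equivalence, as in the work of Andr\'e and Kahn \cite{AK02}; this is set up in \S\ref{prelim}. Taking the cohomology of the Rapoport--Zink complex in that category, we obtain in \S\ref{weight} a new cohomology theory $V$ for varieties over $\bar F$. It satisfies weight--monodromy, but it might be larger than \'etale cohomology. The key point, proved in \S\ref{mixed1}, is that having the correct size is a deformation invariant property: it says that the $V$-class of one explicit cycle vanishes, and such vanishing propagates in smooth families. Degenerations are treated in \S\ref{mixed2}. Two facts about motives over $\bar\F_p$ are needed along the way, and their proofs are deferred to \S\ref{pos} and \S\ref{disc}.

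We do not prove the conjectures for all varieties. For example, our results need not apply to a rigid threefold with bad reduction. As in \cite{CL18}, the semisimplicity of Frobenius is also left open.

\subsection*{Notations and conventions}

We fix a local field $F$ with finite residue field $k$ of characteristic $p$, an algebraic closure $\bar F$ with residue field $\bar k$, and write $W_F$ for the Weil group. A `variety' is smooth, projective and equidimensional. A variety over $\bar F$ has good reduction if it has a smooth projective model over the integers of a finite extension of $F$. Cycles, motives and ample classes have rational coefficients, and Tate twists are usually omitted.

\section{Preliminaries on motives over \texorpdfstring{$\bar k$}{k}}\label{prelim}

In this section all varieties are over $\bar k$. Let $H_\ell$ be $\ell$-adic cohomology for $\ell\neq p$ and rational crystalline cohomology for $\ell=p$, and put $H=\prod_\ell H_\ell$. A class in $H(X)$ is \emph{algebraic} if it is the class of a single cycle. By \cite{Del80,KM74}, each $H_\ell$ satisfies the weak and hard Lefschetz theorems, the characteristic polynomials of Frobenius are rational and independent of $\ell$, and the K\"unneth projectors are algebraic.

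An ample class $L$ on a variety of dimension $n$ thus extends to an action of $\mathfrak{sl}_2$, with lowering operator $\Lambda$, in which $H^{n+r}$ has weight $r$. We write $L^{-r}$ for the inverse of $L^r:H^{n-r}\to H^{n+r}$. If $z\in H^{n+r}(X)$ has even degree and $Lz=0$, put $\nu(z)=\int z\cdot L^{-r}z$. For the product polarisation we have
\begin{equation}\label{nu}
\nu(z\otimes z')=\tbinom{r+r'}{r}^{-1}\nu(z)\nu(z').
\end{equation}

\begin{definition}
A \emph{denominator} is an algebraic class $\omega$ on a connected polarised variety such that $L\omega=0$ and $\nu(\omega)\in\Q^\times$. A class $y\in H(X)$ is \emph{motivated} if $y\otimes\omega$ is algebraic for some denominator $\omega$.
\end{definition}

By \eqref{nu} a product of denominators is a denominator. Hence motivated classes are stable under sums, products, pullback and pushforward. The next lemma shows that they are Andr\'e's motivated classes \cite{And96}, taken in all realisations at once.

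\begin{lemma}
The operators $L^{-r}$, and hence $\Lambda$, are motivated.
\end{lemma}

\begin{proof}
Let $U=H^{\geq n}(X)$, of rank $b$, let $U'=H^{\leq n}(X)$ be its dual, and let $\lambda:U'\to U$ be the algebraic isomorphism which is $L^r$ on $H^{n-r}$. The line $\det U=\det U^{\mathrm{even}}\otimes\det U^{\mathrm{odd}}$ is cut out of $H(X^b)$ by K\"unneth projectors and permutations, and so is $\det U'$. Hence $\omega=\det\lambda\in(\det U)^{\otimes2}$ is algebraic, and so is $\lambda^{-1}\otimes\omega$, by Cramer's rule.

It remains to see that $\omega$ is a denominator. The lines $\det U$ and $\det U'$ are the extreme weight spaces, of weights $\pm s$ say, in a product of exterior powers of $H^{\mathrm{even}}(X)$ and $H^{\mathrm{odd}}(X)$. So $L\omega=0$, and $L^s:\det U'\to\det U$ equals $c\det\lambda$ for some invertible $c$. As a graded module over $L$, each $H_\ell(X)$ has a $\Q$-structure depending only on the Betti numbers, and therefore $c\in\Q^\times$. It follows that $L^{-2s}\omega$ is a non-zero rational multiple of $\det\lambda^{-1}$, which pairs with $\omega$ to $\pm1$.
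\end{proof}

Let $R$ be the ring of motivated classes on a point, and $\M$ the pseudo-abelian $R$-linear rigid category of motives defined by motivated correspondences. The functor $H$ is faithful on $\M$, and characteristic polynomials of endomorphisms have coefficients in $R$.

For a maximal ideal $\m\subset R$, divide $\M$ by the morphisms $u$ such that $\Tr(vu)\in\m$ for all $v$, and let $\M_\m$ be the pseudo-abelian envelope of the result. Each $h^i(X)$ is killed by an exterior or a symmetric power. Hence $\M_\m$ is abelian semisimple \cite[Th\'eor\`eme 9.2.2]{AK02} and, after the usual change of signs, Tannakian \cite[Th\'eor\`eme 7.1]{Del90}. We choose a fibre functor $H_\m$ over an algebraically closed field. This is a Weil cohomology theory with the usual Betti numbers.

\begin{lemma}\label{mhl}
If $L_1,\ldots,L_r$ are ample classes on a variety of dimension $n$, then $L_1\cdots L_r:H^{n-r}_\m\to H^{n+r}_\m$ is bijective.
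\end{lemma}

\begin{proof}
Hard Lefschetz holds for $H_\m$ since $L^{-r}$ is motivated. It implies that restriction to a smooth ample divisor is injective in degrees $<n$, and comparing Betti numbers gives weak Lefschetz. Now restrict to a smooth complete intersection of multiples of $L_1,\ldots,L_{r-1}$, and apply hard Lefschetz for $L_r$.
\end{proof}

\begin{lemma}\label{local}
Let $u$ be a morphism in $\M$.
\begin{enumerate}
\item If there is an $r$ with $\rk H_\ell(u)\leq r\leq\rk H_\m(u)$ for all $\ell$ and $\m$, then $u=uvu$ for some morphism $v$.
\item If every $H_\m(u)$ is bijective, then so is every $H_\ell(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $\m$, choose $v$ such that $u=uvu$ in $\M_\m$. In case (1) the characteristic polynomial of $vu$ is a power of $T$ times a monic $g\in R[T]$ of degree $r$, and $g(0)\notin\m$. If $g(0)$ is non-zero at $\ell$, then $\ker H_\ell(u)$ is the whole generalised kernel of $H_\ell(vu)$, so $u\,g(vu)$ vanishes in $H_\ell$. Thus $g(0)\,u\,g(vu)=0$ in $\M$, and $g(0)^2u\in u\operatorname{Hom}u$. The ideal of those $a\in R$ with $au\in u\operatorname{Hom}u$ therefore lies in no maximal ideal. In case (2), take $\m$ containing the kernel of $R\to H_\ell(\mathrm{pt})$. Then $\det(vu)$ and $\det(uv)$ are not in $\m$, so are non-zero at $\ell$.
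\end{proof}

We can now state the two results whose proofs are deferred. An \emph{elementary} form is a Tate twist of the primitive part of $h^m(X)$, for a polarised variety of dimension $n\geq m$, equipped with a positive rational multiple of
\[ (x,y)\mapsto(-1)^{m(m-1)/2}\int L^{n-m}xy. \]
A bilinear form on an object of $\M_\m$ is \emph{positive} if it is the restriction to a subobject of an orthogonal sum of elementary forms of the same weight. The following is our substitute for the Hodge--Riemann relations.

\begin{proposition}\label{aniso}
Every positive form is non-degenerate.
\end{proposition}

So for positive forms every subobject has an orthogonal complement, orthogonal subobjects meet in zero, and $\ker u^*u=\ker u$ for any morphism $u$ with adjoint $u^*$. The second result is what links different primes.

\begin{proposition}\label{conn}
Every element of $R$ which is algebraic over $\Q$ lies in $\Q$.
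\end{proposition}

\section{The conjectures, statement of the results}\label{state}

For a variety $X/F$ let $H^i_\ell(X)$ be the Weil--Deligne representation attached to its cohomology as in \cite[\S3]{CL18}. If $F$ is $p$-adic and $\ell=p$, it is obtained from $p$-adic \'etale cohomology by Fontaine's construction. Let $M_\bullet$ be the monodromy filtration.

\begin{conjecture}\label{conj}
For all integers $i,j$ the following hold.
\begin{itemize}
\item $C_{\ell,w}(X,H^i)$: the character of $W_F$ on $\Gr^M_jH^i_\ell(X)$ has values in $\Q$, and is the same for all primes $\ell$.
\item $\mathit{WM}(X,H^i)$: $\Gr^M_jH^i_\ell(X)$ is pure of weight $i+j$ for all primes $\ell$.
\end{itemize}
\end{conjecture}

The first statement says exactly that the Frobenius semisimplifications of the $H^i_\ell(X)$ form a $\Q$-compatible system \cite[\S3]{CL18}. Call two varieties over $\bar F$ \emph{deformation equivalent} if they are joined by a chain of smooth projective families over smooth connected $\bar F$-curves. Any two fibres of a smooth projective family over a connected base of finite type are so related.

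\begin{theorem}\label{main1}
Let $X$ be a variety over a local field $F$. If $X_{\bar F}$ is deformation equivalent to a variety with good reduction, then Conjecture \ref{conj} holds for $X$.
\end{theorem}

If $F\cong k(\!(t)\!)$, then $X$ spreads out over an integral $k$-scheme of finite type, and the fibres at closed points have good reduction. So the hypothesis always holds, and the theorem is that of \cite{CL18,Ito05a,LP16}. \emph{From now on $F$ has characteristic $0$.}

Call a variety over $\bar F$ \emph{basic} if it has good reduction or dimension at most $2$. Let $\mathcal S$ be the class of varieties whose Chow motive is a direct summand of a finite sum of Tate twists of products of basic varieties. By a \emph{semistable degeneration} we mean a projective morphism from a smooth $\bar F$-scheme to a smooth connected curve, which is smooth apart from one fibre, that fibre being a reduced divisor with strict normal crossings. Its \emph{strata} are the components of this fibre and their intersections.

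\begin{theorem}\label{main2}
Conjecture \ref{conj} holds for $X$ if $X_{\bar F}$ is deformation equivalent to a member of $\mathcal S$, or to a smooth fibre of a semistable degeneration whose strata lie in $\mathcal S$.
\end{theorem}

\begin{corollary}
Conjecture \ref{conj} holds for a threefold $X$ which is a smooth fibre of a semistable degeneration, in each of the following cases.
\begin{enumerate}
\item All components of the degenerate fibre are uniruled.
\item The smooth fibres are connected with trivial canonical bundle, and no component of the degenerate fibre carries a non-zero regular $3$-form.
\end{enumerate}
\end{corollary}

\begin{proof}
A uniruled threefold is dominated by an iterated blow-up, in points and smooth curves, of the product of a surface with $\P^1$. Hence it lies in $\mathcal S$, which gives (1). In case (2), the relative minimal model program contracts only uniruled divisors. By \cite{Fuj11} it ends with a fibre which either has only uniruled components, or is irreducible with canonical singularities and trivial canonical bundle. The hypothesis excludes the latter, so (1) applies.
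\end{proof}

\section{Weight complexes}\label{weight}

In this section we construct the cohomology theory $V$. If $E$ is a complex in $\M$, we write $E^{a,b}$ for the part of $E^a$ of weight $b$, and call $a+b$ its total degree. We first collect what we need about the motivic form of the weight spectral sequence.

\begin{proposition}\label{E}
There is a $\Q$-linear symmetric monoidal functor $E$ from Chow motives over $\bar F$ to the homotopy category $K^b(\M)$, and a natural morphism $N:E\to E(-1)[2]$, with the following properties.
\begin{enumerate}
\item For every $\ell$, the cohomology of $H_\ell(E(X))$ in bidegree $(a,b)$ is naturally the part $\Gr^W_bH^{a+b}_\ell(X)$ of Frobenius weight $b$, and $N$ induces the monodromy operator. If $X$ is defined over $F$, each $\sigma\in W_F$ acts through an endomorphism of $E(X)$ which does not depend on $\ell$.
\item Suppose that $X$ has dimension $n$ and a projective strictly semistable model, and let $D^{(r)}$ be the disjoint union of the $(r+1)$-fold intersections of components of the special fibre. Then $E(X)$ is the Rapoport--Zink complex
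\[ E^{a,b}=\bigoplus_{s\geq\max(0,-a)}h^{b-2s}(D^{(a+2s)})(-s), \]
whose differential is made of restriction and Gysin maps. The operator $N$ is the standard one up to a positive rational factor, and the Poincar\'e pairing is the standard one up to signs depending only on $a,b,n$. Line bundles on the model act through their restrictions to the $D^{(r)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Psi$ be Ayoub's motivic nearby cycle functor \cite{Ayo07}, \cite[\S\S10--11]{Ayo14}. It preserves constructibility and is insensitive to finite extensions of $F$. It commutes with proper direct images, duality, external products and $\ell$-adic realisation, and it carries a monodromy operator lifting the $\ell$-adic one. Its composite with rigid cohomology is Hyodo--Kato cohomology, compatibly with monodromy \cite{BGV}. We define $E$ by following $\Psi$ with Bondarko's weight complex functor \cite{Bon10}, which is symmetric monoidal \cite{Aok20}, and then with the functor from Chow motives to $\M$. The spectral sequence of the weight complex degenerates at $E_2$ for reasons of weight. An element $\sigma$ identifies $E(X)$, by transport of structure, with a Frobenius twist of itself, and we compose this with a power of the Frobenius morphism. This gives (1).

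For (2) we compute the weight complex of $\Psi(\mathbf 1)$ on the special fibre \cite{Heb11} and push it forward. This is legitimate because weight complexes commute with weight exact functors \cite{Sos19}, such as proper direct image and duality. By absolute purity and constructibility, $\Psi(\mathbf 1)$ lies in the thick subcategory generated by the pure motives $\mathbf 1_D(s)[2s]$, where $D$ runs over the connected components of the $D^{(r)}$. So its weight complex has terms which are sums of these. Give $\mathbf 1_D(s)[2s]$ the degree $2s-\dim D$. Since
\[ \operatorname{Hom}(\mathbf 1_D,\mathbf 1_{D'}(s)[2s])=\mathrm{CH}_{\dim D'-s}(D\cap D'), \]
no morphism lowers the degree, those which preserve it are scalars, and those which raise it by one are multiples of a restriction or Gysin map.

Cancelling contractible summands, we may assume that the differential has no component of degree $0$. Realise at some $\ell\neq p$. The spectral sequence computing the perverse cohomology of $R\Psi\Q_\ell$ from the weight complex then has $d_1=0$, and its higher differentials vanish by weights. Hence the terms of the complex are given by the weight graded pieces of the shifted perverse sheaf $R\Psi\Q_\ell$, and these are the Rapoport--Zink terms \cite{RZ82}, \cite[\S2]{TSa03}. In particular the differential has degree $1$ and $N$ has degree $0$, so both are determined by their $\ell$-adic realisations, which are computed in \emph{loc.\ cit.}

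Each $\mathbf 1_D(s)[2s]$ occurs at most once, and on a connected special fibre all of them are linked by non-zero components of the differential. So we can rescale them by rational numbers to obtain the standard formulae. For the same reason, a self-duality of the complex is unique up to a scalar. The self-duality coming from $\Psi$ is ordinary Poincar\'e duality on the smooth locus, and is therefore the standard one. Finally, a first Chern class on the model acts by a natural transformation $\mathrm{id}\to(1)[2]$, and hence acts termwise.
\end{proof}

Fix a maximal ideal $\m$ of $R$, and let $V(X)=V_\m(X)$ be the cohomology of the image of $E(X)$ in $K^b(\M_\m)$. As $\M_\m$ is semisimple, $V$ is a symmetric monoidal functor to bigraded objects, with signs governed by the total degree. We use $H_\m$ to speak of elements and dimensions.

\begin{proposition}\label{HR}
Suppose that $X$ has dimension $n$ and a projective strictly semistable model, with a relatively ample class $L$. Then $L$ and $N$ extend to commuting actions of $\mathfrak{sl}_2$ on $V(X)$, for which $V^{a,b}(X)$ has weights $a+b-n$ and $a$. If $w$ is the product of the two Weyl elements, then the form $q(x,y)=\int x\cdot wy$ on $V^{a,b}(X)$ is positive, up to a sign depending only on $a,b,n$.
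\end{proposition}

\begin{proof}
Both statements hold for the terms of the Rapoport--Zink complex. Indeed, the sign computation of \cite{GN90} shows that, up to such a sign, $q$ is on $E^{a,b}$ an orthogonal sum of elementary forms. We pass to cohomology by the argument of Deligne given in \cite[\S4]{GN90}.

The differential $d$ commutes with $L$ and $N$ and has weight $(1,1)$. So it generates a copy of $\Q^2\otimes\Q^2$ among the endomorphisms of $E$, with lowest weight vector $d'=w^{-1}dw$. The anticommutator is an equivariant map on
\[ \mathrm{Sym}^2(\Q^2\otimes\Q^2)=(\mathrm{Sym}^2\Q^2\otimes\mathrm{Sym}^2\Q^2)\oplus\Q, \]
and it kills the first summand because $d^2=0$. Hence $\Delta=dd'+d'd$ commutes with both copies of $\mathfrak{sl}_2$.

In each bidegree $d'$ is, up to sign, the adjoint of $d$ for $q$. So $\im d$ and $\im d'$ are orthogonal, and Proposition \ref{aniso} gives $\ker\Delta=\ker d\cap\ker d'$ and $\ker d=\im d\oplus\ker\Delta$. Thus $V(X)\cong\ker\Delta$, which inherits both structures.
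\end{proof}

\section{Cohomology over mixed characteristic local fields I}\label{mixed1}

Here we prove Theorem \ref{main1}, by showing that the following property implies Conjecture \ref{conj} and is invariant under deformation.

\begin{definition}
A Chow motive over $\bar F$ is \emph{split} if its image under $E$ is isomorphic to a complex with zero differential.
\end{definition}

Split motives are stable under sums, tensor products, twists and direct summands. By Proposition \ref{E}(2), varieties with good reduction are split. Since $H$ is faithful, a homologically trivial cycle on a split variety has zero class in $V$.

\begin{proposition}\label{splitconj}
If $X_{\bar F}$ is split, then Conjecture \ref{conj} holds for $X$.
\end{proposition}

\begin{proof}
We may assume that $E=E(X)$ has zero differential. By \cite[Theorem 6.5]{dJ96} there is an alteration $X'\to X_{\bar F}$ such that $X'$ has a projective strictly semistable model. Then $V(X)$ is a direct summand of $V(X')$, compatibly with $N$. By Proposition \ref{HR}, the map $N^a:E^{-a}\to E^a$ is an isomorphism in every $\M_\m$, and by Lemma \ref{local}(2) it is one in every $H_\ell$. This is $\mathit{WM}(X,H^i)$.

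It follows that $\Gr^M_jH^i_\ell(X)=H_\ell(E^{-j,i+j})$. So the traces of a given $\sigma\in W_F$ on these spaces are the components of a single element of $R$. A fixed power of $\sigma$ acts on $\Gr^WH_\ell(X')$ through a power of the Frobenius of the $D^{(r)}$. Hence the eigenvalues of $\sigma$, for all $\ell$, are roots of one non-zero rational polynomial. The trace is therefore algebraic over $\Q$, and it is rational by Proposition \ref{conn}.
\end{proof}

Let $b^+$ and $b^-$ be the sums of the even and of the odd Betti numbers of $X$. Let $\lambda$ be the rectangular partition of $m=(b^++1)(b^-+1)$ with $b^++1$ rows. We write $c_X$ for the corresponding central idempotent of $\Q[S_m]$, viewed as a cycle on $X^m\times X^m$. The Schur functor $S_\lambda$ kills a super vector space of dimension $(v^+|v^-)$ if and only if $v^+\leq b^+$ and $v^-\leq b^-$ \cite[Corollaire 1.9]{Del02}. In particular $c_X$ is homologically trivial.

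\begin{lemma}\label{crit}
The following are equivalent.
\begin{enumerate}
\item $X$ is split.
\item The class of $c_X$ in $V_\m(X^{2m})$ is zero for all $\m$.
\item $\dim V_\m(X)\leq b^++b^-$ for all $\m$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have already seen that (1) implies (2). Condition (2) says that $S_\lambda V_\m(X)=0$, which gives (3). By Proposition \ref{E}(1), the total differential $d$ of $E(X)$ has the same rank $r$ in every $H_\ell$, and (3) says that its rank in every $H_\m$ is at least $r$. Lemma \ref{local}(1) then gives $d=dvd$, where we may take $v$ of degree $-1$. As $\M$ is pseudo-abelian, $E(X)$ is the sum of a contractible complex and one with zero differential.
\end{proof}

\begin{lemma}\label{surf}
Varieties of dimension at most $2$ are split. Hence so are all members of $\mathcal S$.
\end{lemma}

\begin{proof}
By alterations we may assume that $X$ is a surface as in Proposition \ref{E}(2). The components of $d$ leaving total degree $\leq1$ are of three kinds: maps between Artin motives, maps between motives $h^1$, and maps from Artin motives given by divisor classes. Each satisfies $d=dvd$ with $v$ algebraic. For the second kind this is Poincar\'e reducibility, and for the third it holds because numerically trivial divisors are homologically trivial. So these components have the same rank in $H_\m$ as in $H_\ell$, and $V(X)$ has the usual dimensions in total degrees $0$ and $1$. Duality gives degrees $3$ and $4$, and the Euler characteristic gives degree $2$. Now apply Lemma \ref{crit}.
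\end{proof}

The next proposition replaces the local constancy of cohomology in a smooth family. Its proof is a $\partial\bar\partial$-lemma of the kind found in \cite{GN90,BGS97}.

\begin{proposition}\label{prinB}
Let $\mathcal Y\to B$ be a flat morphism from a variety over $\bar F$ to a curve, $Y$ a smooth fibre, and $x\in V(\mathcal Y)$. If $[Y]\cdot x=0$, then $x|_Y=0$.
\end{proposition}

\begin{proof}
We may assume that $\mathcal Y$ is connected. Apply \cite[Theorem 6.5]{dJ96} to a projective model of $\mathcal Y$ and the closure of $Y$. We get an alteration $\pi:\mathcal Y'\to\mathcal Y$ such that $\pi^*Y=\sum m_\alpha D_\alpha$ has strict normal crossings support. Moreover $\mathcal Y'$ has a projective strictly semistable model, in which the closures of the $D_\alpha$ and of the $D_{\alpha\beta}=D_\alpha\cap D_\beta$ are again strictly semistable. Fix a relatively ample class on this model, and put
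\[ V_0=V(\mathcal Y'),\qquad V_1=\bigoplus_\alpha V(D_\alpha),\qquad V_2=\bigoplus_{\alpha<\beta}V(D_{\alpha\beta}). \]
Weight the pairings on $D_\alpha$ and $D_{\alpha\beta}$ by $m_\alpha$ and $m_\alpha m_\beta$. Then the conclusions of Proposition \ref{HR} hold for each $V_i$.

Let $\rho_0:V_0\to V_1$ be restriction, and define $\rho_1:V_1\to V_2$ by $(\rho_1y)_{\alpha\beta}=y_\beta-y_\alpha$. Their transposes for the Poincar\'e pairings are the weighted Gysin maps
\[ \gamma_0y=\sum_\alpha m_\alpha i_*y_\alpha,\qquad(\gamma_1z)_\beta=\sum_{\alpha\neq\beta}m_\alpha i_*z_{\alpha\beta}, \]
where $z_{\beta\alpha}=-z_{\alpha\beta}$. We have $\rho_1\rho_0=0$ and $\gamma_0\gamma_1=0$, and $\gamma_0\rho_0$ is multiplication by $\pi^*[Y]$. Since $\pi^*Y$ restricts trivially to each $D_\alpha$, we also have
\begin{equation}\label{anti}
\rho_0\gamma_0+\gamma_1\rho_1=0.
\end{equation}

All four maps commute with $L$, and raise the corresponding weight by one. They also commute with the copy of $\mathfrak{sl}_2$ attached to $N$. So each such map $u$ satisfies $w^{-1}uw=\pm[\Lambda,u]$, and in each bidegree the adjoints for $q$ are
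\[ \rho_i^*=\pm[\Lambda,\gamma_i],\qquad\gamma_i^*=\pm[\Lambda,\rho_i]. \]
Taking the bracket of \eqref{anti} with $\Lambda$, we find that on $V_1$
\[ \rho_0\rho_0^*\pm\rho_1^*\rho_1=\pm\gamma_0^*\gamma_0\pm\gamma_1\gamma_1^*. \]
Write $\ker\gamma_0=\im\gamma_1\oplus K$, with $K=\ker\gamma_0\cap\ker\gamma_1^*$. The right hand side vanishes on $K$. The images of $\rho_0$ and $\rho_1^*$ are orthogonal, so they meet in zero. Hence $\rho_0\rho_0^*$, and therefore $\rho_0^*$, vanishes on $K$. In other words $K$ is orthogonal to $\im\rho_0$, and so
\[ \im\rho_0\cap\ker\gamma_0\subset\im\gamma_1. \]

By hypothesis $\rho_0\pi^*x$ lies in the left hand side. Let $\pi_\alpha:D_\alpha\to Y$ be the projections. The map $\sum m_\alpha\pi_{\alpha*}:V_1\to V(Y)$ kills $\im\gamma_1$, by antisymmetry. By the projection formula it sends $\rho_0\pi^*x$ to $\deg(\pi)\,x|_Y$. Hence $x|_Y=0$.
\end{proof}

\begin{theorem}\label{def}
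A variety which is deformation equivalent to a split variety is split.
\end{theorem}

\begin{proof}
Let $X_0$ and $X_1$ be fibres of a smooth projective family over a smooth connected curve, with $X_0$ split. All fibres have the same Betti numbers, and so the same $\lambda$ and $m$. Choose a smooth projective compactification $\mathcal Y\to B$ of the $2m$-fold fibre power of the family, and let $Y_i=X_i^{2m}$. Graphs of permutations exist in families, so there is a cycle $c$ on $\mathcal Y$ which restricts to $c_{X_i}$ on $Y_i$.

Fix $\m$. By Lemma \ref{crit} we have $c|_{Y_0}=0$ in $V$, and so $[Y_0]\cdot c=0$. The curve $B$ is split, so any two of its points have the same class in $V(B)$. Hence $[Y_1]\cdot c=0$, and $c|_{Y_1}=0$ by Proposition \ref{prinB}. By Lemma \ref{crit} again, $X_1$ is split.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Varieties with good reduction are split, so $X_{\bar F}$ is split by Theorem \ref{def}. Now apply Proposition \ref{splitconj}.
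\end{proof}

\begin{remark}
Direct summands of split motives are split. So Theorems \ref{main1} and \ref{main2} extend to any variety which is the image of a product of the varieties they cover.
\end{remark}

\section{Cohomology over mixed characteristic local fields II}\label{mixed2}

We turn to Theorem \ref{main2}. The extra ingredient is classical Hodge theory, for which we fix an embedding $\bar F\subset\C$.

\begin{lemma}\label{image}
Let $u$ be a homogeneous correspondence between members of $\mathcal S$, and $z$ a cycle on its target. If the Betti class of $z$ lies in the image of $u$, then so does its class in $V$.
\end{lemma}

\begin{proof}
We may replace source and target by sums of twists of products of basic varieties. These are split, so we regard their images under $E$ as graded objects of $\M$. For a suitable polarisation, a basic variety has an operator $\Lambda$ in $\M$ which realises to the usual one. For good reduction we take that of the special fibre, and in dimension at most $2$ it is algebraic. So the same holds for the source and target of $u$.

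Let $u^*$ be the adjoint of $u$ for the Hodge--Riemann polarisations. It is built from the transpose of $u$ and the operators $L$ and $\Lambda$. It therefore defines a morphism in $\M$, whose realisations correspond to $u^*$ under the comparison isomorphisms. In Betti cohomology $u^*u$ is semisimple with the same kernel as $u$. So there is a rational polynomial $g$ such that $v=g(u^*u)u^*$ satisfies $uvu=u$, and hence $uvz=z$. This last identity holds in every $H_\ell$, hence in $\M$, hence in $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Lemma \ref{surf}, Theorem \ref{def} and Proposition \ref{splitconj}, it suffices to show that a smooth fibre $X_1$ of the given degeneration is split. Define $\mathcal Y\to B$ and $c$ as in the proof of Theorem \ref{def}. By \cite{Har01}, we may choose $\mathcal Y$ so that, near the degenerate fibre, it is semistable and is obtained from the fibre power by toroidal blow-ups. Let $Y_0=\sum D_\alpha$ be its degenerate fibre.

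Each $D_\alpha$ is stratified by torsors under split tori over products of open strata of the original degeneration. So its motive lies in the thick subcategory generated by twists of products of closed strata. Being pure, it is a direct summand of a sum of these \cite[Theorem 4.3.2]{Bon10}. Thus $D_\alpha\in\mathcal S$.

Let $\rho$ be restriction to $\coprod D_\alpha$, and $\gamma$ the Gysin map. In Betti cohomology $c$ vanishes on the nearby fibres. By the Clemens--Schmid sequence and strictness for weights, $\rho c$ therefore lies in the image of $\rho\gamma$. By Lemma \ref{image} we can write $\rho c=\rho\gamma y$ in $V$, and then
\[ [Y_1]\cdot c=[Y_0]\cdot c=\gamma\rho\gamma y=[Y_0]\cdot\gamma y=0. \]
Proposition \ref{prinB} and Lemma \ref{crit} now show that $X_1$ is split.
\end{proof}

\section{Hard Lefschetz and the proof of Proposition \ref{aniso}}\label{pos}

In the last two sections all varieties are over $\bar k$. We will twice use the following fact. If $z$ is a cycle of codimension $c>\frac12\dim X$, then there is a vector bundle on $X$ with total Chern class $1+\mu z$, for some integer $\mu>0$. Indeed, the Chern character is rationally bijective, and every element of $K_0(X)$ is the difference of a vector bundle and a trivial one.

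\begin{proof}[Proof of Proposition \ref{aniso}]
Suppose that some positive form is degenerate. We will construct a counterexample to Lemma \ref{mhl}. All computations take place in $H_\m$.

\emph{Step 1: two cycles of opposite sign.} There is an orthogonal sum $U$ of elementary forms with a non-zero totally isotropic subobject. Let $e$ be a projector onto this subobject. For the form $q(a,b)=\Tr(a^*b)$ on $\operatorname{End}(U)$ we have $q(e,e)=0$ and $q(e,1)\neq0$, so $q$ represents $-1$.

Now $q$ is induced by the product form on $U\otimes U$. A tensor product of primitive classes is primitive, and the product of two elementary forms is the restriction of an elementary form. Hence there are primitive motivated classes $y_i$ of codimension $j_i$, on connected polarised varieties $X_i$, whose norms for suitable elementary forms add up to $-1$.

Choose $j>\max j_i$, and let $T$ be a high power of $\P^1$. In each codimension between $1$ and $j$, the primitive cycles on $T$ form a positive definite rational quadratic space of large dimension. We can therefore find orthogonal primitive cycles $t_i$ of codimension $j-j_i$, and a primitive cycle $t$ of codimension $j$, with any prescribed positive rational norms. For suitable choices, the primitive classes $t$ and $\sum y_i\otimes t_i$ on $\prod X_i\times T$ have norms $1$ and $-1$.

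Apply to these two classes the highest power of $L$ which does not kill them, and tensor with a common denominator. By \eqref{nu} we obtain a connected polarised variety $(X,L)$ of dimension $n$, and algebraic classes $z_1,z_2\in H^{n+r}_\m(X)$ with $r\geq1$, such that
\[ Lz_1=Lz_2=0,\qquad\nu(z_1)=-\nu(z_2)=\nu\in\Q^\times. \]

\emph{Step 2: a non-real eigenvalue.} Put $c=n+r$ and $\theta_i=L^{-r}z_i$. On $X\times X$ let $L$ denote the product polarisation, and set
\[ \gamma=z_1\otimes z_2,\qquad y=\theta_1\otimes1+\sqrt{-1}\,(1\otimes\theta_2),\qquad y^*=z_1\otimes\mathrm{pt}+\sqrt{-1}\,(\mathrm{pt}\otimes z_2). \]
Then $\gamma$ has codimension $c$, and
\[ L^cy=\tbinom cn\bigl(\textstyle\int_XL^n\bigr)y^*,\qquad\gamma y=-\sqrt{-1}\,\nu y^*,\qquad L\gamma=Ly^*=\gamma y^*=0. \]
Choose a bundle of rank $f+1$ with total Chern class $1+\mu\gamma$. Let $\pi:P\to X\times X$ be its projectivisation, with tautological class $\xi$. Then $\pi_*\xi^{f+s}$ is $1$ for $s=0$, is $\pm\mu\gamma$ for $s=c$, and is zero otherwise.

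Put $d=c+f$, so that $y$ has degree $\dim P-d$. A class $x$ on $P$ is determined by the classes $\pi_*(\xi^sx)$. The formulae above therefore show that monomials in $L,\xi$ of degree greater than $d$ kill $y$. They also show that, for $\Phi\in\Q[L,\xi]$ homogeneous of degree $d$,
\[ \Phi\cdot y=\lambda(\Phi)\,\xi^fy^*\quad\text{with }\lambda(\Phi)\in\Q(\sqrt{-1}). \]
Explicitly, $\lambda((L+t\xi)^d)=t^f(\alpha+\sqrt{-1}\,\beta t^c)$ for some $\alpha,\beta\in\Q^\times$.

Fix a small rational $t>0$ such that $A=L+t\xi$ is ample. The logarithmic derivative of the last expression is not real at $t$. Hence
\[ \phi:\Q L+\Q\xi\to\Q(\sqrt{-1}),\qquad\phi(A')=\lambda(A^{d-1}A')/\lambda(A^d), \]
is an isomorphism of $\Q$-vector spaces, with $\phi(A)=1$. Extend it to an isomorphism $\R L+\R\xi\to\C$. If $s$ is a large integer, there is then a real ample class $A'$ near $A$ such that $\phi(A')^s=-1$.

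\emph{Step 3: passing to a power.} On $P^s$ we use subscripts, taken modulo $s$, to indicate pullback from a factor. Let $B_1,\ldots,B_{sd}$ be rational combinations of the $L_i$ and $\xi_i$. By Step 2,
\[ B_1\cdots B_{sd}\cdot y^{\otimes s}=\Theta(B_1,\ldots,B_{sd})\,(A^dy)^{\otimes s}, \]
where $\Theta$ is multilinear with values in $\Q(\sqrt{-1})$. Extend $\Theta$ to real classes, and evaluate it on the $sd$ factors of
\[ \prod_{i=1}^sA_i^{d-1}(A_i+A'_{i+1}). \]
Only two terms in the expansion have degree $d$ on every factor of $P^s$, so the value is $1+\phi(A')^s=0$. If we add $C_1$ to the factor $A_1+A'_2$, for $C\in\R L+\R\xi$, the value becomes $\phi(C)$.

Now perturb all $sd$ classes slightly, so that each is rational and is ample on every factor. Then $\Theta$ is small, and its dependence on $C$ is still through a rational isomorphism close to $\phi$. So we can make $\Theta$ vanish by adding a small rational $C_1$. The class being modified has first component close to $A$, so it remains ample. We have found $sd$ ample classes on $P^s$ whose product kills the non-zero class $y^{\otimes s}$, which has degree $\dim P^s-sd$. This contradicts Lemma \ref{mhl}.
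\end{proof}

\section{Discriminants and the proof of Proposition \ref{conn}}\label{disc}

Let $X$ be connected of dimension $n=2j+1\geq3$. For a smooth ample divisor $Y$, let $\Van_\ell(Y)$ be the orthogonal complement of $H^{2j}_\ell(X)(j)$ in $H^{2j}_\ell(Y)(j)$. By hard Lefschetz it is a non-degenerate quadratic space. We will compare different primes by means of its discriminant.

Call a line bundle \emph{admissible} if it has the form $\mathcal A=\mathcal A_0\otimes\tau^*\mathcal H^{n+1}$, where $\tau$ is a birational morphism from $X$ to a variety, and $\mathcal A_0$ and $\mathcal H$ are very ample.

\begin{lemma}\label{mono}
If $\mathcal A$ is admissible and $\ell\neq p$, then the geometric monodromy group of $\Van_\ell$, over the smooth members of $|\mathcal A|$, is Zariski dense in the orthogonal group.
\end{lemma}

\begin{proof}
Let $x\in X$ be a general point. Sections vanishing doubly at $x$ have arbitrary quadratic part at $x$, and generate the $1$-jets at every other point. So a general singular member has just one singular point, which is ordinary quadratic, and a general pencil is a Lefschetz pencil. By \cite[\S4.4]{Del80}, the monodromy is absolutely irreducible, and is either Zariski dense or finite.

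We exclude the second case by counting points modulo $p$, following an idea of Katz \cite[Expos\'e XX]{SGA7}. Work over a large field of definition $\F_q$. If the geometric monodromy is finite then so is the arithmetic monodromy, since the centraliser of the former in the orthogonal group is $\pm1$. The intermediate extension of $\Van_\ell$ to $|\mathcal A|$ is then a constituent of the direct image of $\Q_\ell$ under an alteration. By the decomposition theorem and Deligne's integrality theorem \cite[Expos\'e XXI, \S5]{SGA7}, its Frobenius traces are algebraic integers. Twisted by $(-j)$, it is the only geometrically non-constant perverse constituent of the cohomology of the universal divisor, by the theory of the Radon transform \cite[Chapter IV]{KW01}. Hence $\#Y(\F_q)$ is the same modulo $p$ for all members $Y$, singular or not.

Fix $Y'\in|\mathcal A_0|$, and put $U=X\setminus Y'$. Apply this to the members $Y'+H_1+\cdots+H_{n+1}$, where the $H_i\in\tau^*|\mathcal H|$ need not be distinct. By inclusion and exclusion, $\#(U\cap H_1\cap\cdots\cap H_{n+1})(\F_q)$ is independent of the $H_i$ modulo $p$. But this intersection can be empty, or can be a single rational point.
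\end{proof}

Let $x=(x_\ell)$ be a family of non-zero elements of the coefficient fields. We say that $x$ is \emph{global} if there is an $r\in\Q^\times$ such that $rx_\ell$ is a square for all $\ell\neq p$, and $rx_p$ has even valuation. Global families form a group.

\begin{lemma}\label{global}
Suppose that $\mathcal A$ is admissible, and that so is $\mathcal A(-2D)$ on the blow-up of $X$ at some point, with exceptional divisor $D$. Then for every smooth $Y\in|\mathcal A|$, the family of discriminants of the $\Van_\ell(Y)$ is global.
\end{lemma}

\begin{proof}
The statement does not depend on $Y$. For $\ell\neq p$ this is because $\Van_\ell$ is a local system. For $\ell=p$, the integral crystalline cohomology of $Y$ is unimodular modulo torsion. So the valuation in question has the same parity as that of the discriminant of the form $\int c_1(\mathcal A)xy$ on $H^{2j}_p(X)$.

Suppose first that $\Van_\ell$ has even rank. By Lemma \ref{mono} and the Chebotarev theorem, we can choose $Y$ over a finite field so that its Frobenius $\varphi$ has no eigenvalue $\pm1$ on $\Van_\ell(Y)$. This holds for one $\ell$, and hence for all. The form $(x,(\varphi-\varphi^{-1})y)$ is then symplectic, so its determinant is a square. Thus the discriminant is the class of $\det(\varphi-\varphi^{-1})$, which is rational and independent of $\ell$.

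Suppose next that the rank is odd. A smooth member $\tilde Y$ of $|\mathcal A(-2D)|$ resolves a member of $|\mathcal A|$ with one ordinary quadratic singularity. For $\ell\neq p$, the space $\Van_\ell(Y)$ is the orthogonal sum of $\Van_\ell(\tilde Y)$ and the line spanned by the vanishing cycle, which has square $2(-1)^j$ \cite[Expos\'e XV]{SGA7}. For $\ell=p$, blowing up multiplies the discriminant of the form on $H^{2j}_p(X)$ by $\pm2$. So the claim follows from the even case.
\end{proof}

\begin{proof}[Proof of Proposition \ref{conn}]
It suffices to show that $R$ has no idempotents other than $0$ and $1$. Indeed, $R$ is reduced, so an algebraic element then generates a number field. This field embeds in $\Q_\ell$ for all $\ell\neq p$, and so equals $\Q$.

Let $e$ be an idempotent which is $0$ at $\ell_0$ and $1$ at $\ell_1$. Choose a denominator $\omega$ with $e\omega$ algebraic. Tensor $e\omega$ with a point of $\P^1$ and with a primitive divisor class $t$ on a rational surface of large Picard number. This gives a cycle $z'$ of positive dimension, killed by $L$, and of weight $r\geq1$. Put $z=z'\otimes1$ on the product with $\P^{r-1}$, whose hyperplane class we call $h$. Then
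\[ (L+h)^{-1}z=\sum_{i=0}^{r-1}(-h)^iL^{r-1-i}(L^{-r}z'). \]
We have thus found a polarised variety $(X,L)$ of dimension $2j+1\geq3$, with $L$ integral after scaling, and a cycle $z$ of dimension $j$ such that
\[ \int zL^j=0,\qquad\int z\cdot L^{-1}z=ce,\quad c\in\Q^\times. \]
By varying $t$ we can give $c$ any absolute value, without changing $(X,L)$. Put $d=\int L^{2j+1}$, and arrange that $c/d$ has odd valuation at both $\ell_0$ and $\ell_1$.

Choose a bundle $\mathcal E$ of rank $f>j$ with total Chern class $1+\mu z$. For $a$ large, the locus $Z$ where $f-j$ general sections of $\mathcal E(aL)$ are dependent is smooth of dimension $j$ \cite{Kle69}. It is connected, being isomorphic to the zero scheme of a section of an ample bundle on $X\times\P^{f-j-1}$ (see \cite{FL81}). Its class is $\mu z+bL^{j+1}$, where $b=\binom f{j+1}a^{j+1}$.

For $m$ large, a general $Y\in|mL|$ containing $Z$ is smooth, because $2j<\dim X$. Let $\tilde Y$ be its strict transform in the blow-up of $X$ along $Z$. For $m$ large, Lemma \ref{global} applies to both $Y$ and $\tilde Y$. Classes in $\Van_\ell(Y)$ which are orthogonal to $[Z]$ pull back into $\Van_\ell(\tilde Y)$. By the blow-up formula, the dimension of $\Van_\ell(\tilde Y)$ is one less than that of $\Van_\ell(Y)$. Hence $\Van_\ell(Y)$ is the orthogonal sum of $\Van_\ell(\tilde Y)$ and the line spanned by the projection of $[Z]$. The square of this projection is therefore global. Multiplied by $m$, it equals
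\[ g=m\,(Z\cdot Z)_Y-b^2d-\mu^2ce, \]
where $(Z\cdot Z)_Y$ is an integer.

Let $g_0,g_1\in\Q^\times$ be the values of $g$ for $e=0$ and $e=1$. Take first $a$, and then $m$, divisible by a high power of $\ell_0\ell_1$. At each of these two primes, $g_0$ then has the valuation of $b^2d$, and $g_1$ has that of $\mu^2c$. So $g_1/g_0$ has odd valuation at both.

Let $r_0\in\Q^\times$ witness that $g$ is global. At every $\ell\neq p$, one of $r_0g_0$ and $r_0g_1$ is a square. A group is not the union of two proper subgroups, so by the Chebotarev theorem one of them is a square in $\Q$. If it is $r_0g_0$, then $g_1/g_0$ has even valuation at $\ell_1$. If it is $r_0g_1$, then $g_1/g_0$ has even valuation at $\ell_0$. In either case we have a contradiction.
\end{proof}

\end{document}
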